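\documentclass{article}
\usepackage{amsmath,amssymb}
\def\bk{\Bbbk}
\def\rk{{\rm rk}\,}
\def\LL{{\mathbb L}}

\title{The ranks of almost all homotopy groups\\ of a finite complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The known growth theorems for the rational homotopy of a finite complex concern sums of ranks over blocks of consecutive degrees. We determine the growth of the individual ranks, outside a set of degrees of density zero. {\bf Theorem 1}: If $X$ is a simply connected finite complex of dimension $n$, there are integers $g_1,\ldots,g_s<n$ and reals $\alpha_1,\ldots,\alpha_s>0$ as follows. The group $\pi_{k+1}(X)$ is finite for every large $k$ divisible by no $g_i$. For almost all other $k$ its rank is $\exp((\alpha(k)+o(1))k)$, where $\alpha(k)=\max\{\alpha_i : g_i\mid k\}$. {\bf Theorem 2} is the corresponding statement for graded Lie algebras of finite polydepth in characteristic zero.
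\end{abstract}

\vspace{5mm}\noindent {\bf AMS Classification} : 55P62, 55Q52, 17B55, 17B70

\vspace{2mm}\noindent {\bf Key words} : Homotopy groups, graded Lie algebras, depth, exponential growth, primes in progressions.

\vspace{5mm}

The ground field $\bk$ has characteristic zero. Graded Lie algebras have the form $L=\{L_k\}_{k\geq 1}$ with each $L_k$ finite dimensional, and modules are graded. We write $V^{\#}$ for the graded dual of $V$, $\land V$ for the free graded commutative algebra on $V$, and $\LL(V)$ for the free graded Lie algebra. A space $V=\{V_k\}_{k\geq 0}$ has {\sl polynomial growth} if $\dim V_k$ is bounded by a polynomial in $k$. A statement holds for {\sl almost all} members of a set of positive integers if the exceptions have natural density zero. We put $\log 0=-\infty$.

Let $X$ be a simply connected finite CW complex of dimension $n$. Its homotopy Lie algebra $L_X=\pi_*(\Omega X)\otimes{\mathbb Q}$ satisfies
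$$\dim (L_X)_k=\rk \pi_{k+1}(X)\,.$$
Suppose $L_X$ is infinite dimensional. Then each block of $n-1$ consecutive degrees $\geq 2$ contains an infinite homotopy group (\cite{Gaps}, \cite{Book}). F\'elix, Halperin and Thomas showed that the sum of the ranks over such a block outgrows every polynomial (\cite{Brackets}, \cite{Poly}), and later \cite{Annals} that
$$\sum_{i=k+2}^{k+n}\rk\pi_i(X)=\exp((\alpha_X+o(1))k)\,,\qquad 0<\alpha_X<\infty\,.$$
Error terms are given in \cite{Canad}, and for the Betti numbers of $\Omega X$ in \cite{LLL}.

These formulas do not say which groups in a block are infinite, or how large any one of them is. Lambrechts \cite{La} obtained finer asymptotics under an analytic hypothesis on a Poincar\'e series. Without such a hypothesis, the closest result we know is that the even part of $L_X$ has the same exponential growth rate as $L_X$ \cite{Odd}.

The purpose of this paper is to treat the degrees one at a time. Given positive integers $g_1,\ldots,g_s$ and numbers $\alpha_1,\ldots,\alpha_s\in(0,\infty]$, call $k$ {\sl admissible} if some $g_i$ divides $k$, and then put
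$$\alpha(k)=\max\{\,\alpha_i : g_i\mid k\,\}\,.$$

\vspace{3mm}\noindent {\bf Theorem 1.} {\sl Let $X$ be a simply connected finite CW complex of dimension $n$. There are positive integers $g_1,\ldots,g_s<n$ $(s\geq 0)$, positive reals $\alpha_1,\ldots,\alpha_s$ and a constant $B$ such that
\begin{enumerate}
\item[(i)] $\pi_{k+1}(X)$ is finite for all but finitely many inadmissible $k$;
\item[(ii)] $\rk\pi_{k+1}(X)\leq B\exp(\alpha(k)k)$ for all admissible $k$;
\item[(iii)] as $k\to\infty$ through the admissible integers outside a set of density zero,
$$\rk\pi_{k+1}(X)=\exp\big((\alpha(k)+o(1))k\big)\,.$$
\end{enumerate}}

In particular, up to density zero, the set of $k$ for which $\pi_{k+1}(X)$ is infinite is a finite union of sets $g{\mathbb N}$. Every such union occurs (Example 2).

\vspace{3mm}\noindent {\bf Corollary.} {\sl Let $X$ be as in Theorem 1.
\begin{enumerate}
\item[(i)] In any arithmetic progression of degrees, either only finitely many $\pi_k(X)$ are infinite, or for some $\varepsilon>0$ a positive proportion of them have rank at least $\exp(\varepsilon k)$.
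\item[(ii)] Suppose $\pi_{k+1}(X)$ is infinite for infinitely many $k$ with no prime factor less than $n$. Then for some $\varepsilon>0$, $\rk\pi_k(X)\geq\exp(\varepsilon k)$ for almost all $k$.
\end{enumerate}}

Theorem 1 comes from a theorem about Lie algebras. Recall that $L$ has {\sl finite depth} if ${\rm Ext}_{UL}(\bk,UL)\neq 0$, and {\sl finite polydepth} \cite{Poly} if ${\rm Ext}_{UL}(M,UL)\neq 0$ for some module $M$ of polynomial growth. If $X$ is simply connected, with rational homology of finite type and finite Lusternik--Schnirelmann category, then $L_X$ has finite depth \cite{Rad}.

\vspace{3mm}\noindent {\bf Theorem 2.} {\sl Let $L$ be a graded Lie algebra of finite polydepth. There are positive integers $g_1,\ldots,g_s$ $(s\geq 0)$, numbers $\alpha_1,\ldots,\alpha_s\in(0,\infty]$ and a constant $B$ such that
\begin{enumerate}
\item[(i)] the sum of $\dim L_k$ over the inadmissible $k\leq N$ is $O(\log N)$, and it is bounded if $L$ has finite depth;
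\item[(ii)] $\dim L_k\leq B\exp(\alpha(k)k)$ for all admissible $k$;
\item[(iii)] if $\beta<\alpha_i$, then $\dim L_k\geq\exp(\beta k)$ for almost all multiples $k$ of $g_i$.
\end{enumerate}}

We discard any pair $(g_i,\alpha_i)$ whose removal does not change the function $\alpha$. The remaining pairs are determined by $L$, and we call the remaining $g_i$ the {\sl periods} of $L$.

\vspace{3mm}\noindent {\bf Theorem 3.} {\sl Let $L$ have finite polydepth. Suppose that the centralizer of some $L_e$ is finite dimensional, or that $L$ has no infinite dimensional abelian sub Lie algebra. Then the inequality in Theorem 2(iii) holds for all large multiples of $g_i$. This applies in particular if $L$ has finite global dimension.}

\vspace{3mm}\noindent {\bf Theorem 4.} {\sl Let $X$ be a simply connected space with rational homology of finite type, and suppose $L_X$ has finite depth. Then each period of $L_X$ divides $m-1$ for some $m\geq 2$ with $H_m(X;{\mathbb Q})\neq 0$.}

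\vspace{3mm}
The main step is Proposition 1. It says that if $L_e$ is large, then $L$ is large along a long progression $c+ie$, where $c$ is positive and bounded independently of $e$. After division by a bounded factor such a progression contains many primes. These primes serve in turn as differences of new progressions, which together cover almost all admissible degrees.

\vspace{3mm}\noindent {\bf Remark}. We have not been able to remove the exceptional set in general. We do not know whether it can be infinite, for a finite complex or even for a Lie algebra of finite depth.

\section{Iterated adjoint actions}

In Sections 1--3, $L$ has finite polydepth and $\ell_k=\dim L_k$. The adjoint action of $UL$ is written $u\cdot x$. We use the following results of \cite{Poly} (Proposition 1 and Theorems 3 and 5 there).
\begin{enumerate}
\item[(P1)] An ideal of $L$ has finite polydepth. So does a sub Lie algebra $K$ for which every orbit $UK\cdot x$ in $L/K$ has polynomial growth.
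\item[(P2)] Suppose $K$ has finite polydepth, and is solvable or has polynomial growth. Then $K_{\rm even}$ is finite dimensional and $\sum_{k\leq N}\dim K_k=O(\log N)$.
\end{enumerate}

Fix $d$ and a module $M$ of polynomial growth with ${\rm Ext}^d_{UL}(M,UL)\neq 0$. If $L$ has finite depth take $M=\bk$. This Ext is dual to the homology, in wedge degree $d$, of the Chevalley--Eilenberg complex
$$C=(\land sL\otimes M\otimes (UL)^{\#},\partial)\,.$$
Fix a homogeneous cycle $z$ of wedge degree $d$ that is not a boundary. Choose $b\geq 1$ so that
$$z\in\land^d sW\otimes M_{\leq b}\otimes((UL)_{\leq b})^{\#}\,,\qquad\mbox{where } W=L_{\leq b}\,.$$
Constants denoted by $B$, $B_0,\ldots$ depend only on $L$ and these choices.

The first lemma extends Lemma 5 of \cite{Asym}, which treats finite depth.

\vspace{3mm}\noindent {\bf Lemma 1.} {\sl The centralizer $Z$ of $W$ in $L$ has polynomial growth.}

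\vspace{3mm}\noindent {\bf proof:} Let $E$ be generated by $W$, and put $M'=UE\cdot M_{\leq b}$. Then $z$ is a non-bounding cycle in $\land sE\otimes M'\otimes(UL)^{\#}$. Since $UL$ is $UE$-free, $E$ has finite polydepth. By (P1) and (P2), its centre $Z\cap E$ has polynomial growth and a finite dimensional even part.

Suppose $x\in Z$ is homogeneous of large degree, $x\notin E$ and $x\cdot M_{\leq b}=0$. The sub Lie algebra $F$ spanned by $x$ and $[x,x]$ commutes with $E$, meets $E$ trivially and annihilates $M'$. Write $UL\cong UF\otimes UE\otimes T$. Then $\land s(F\oplus E)\otimes M'\otimes(UL)^{\#}$ is the tensor product of $\land sF\otimes(UF)^{\#}$ with a second complex. Since $\deg x>b$, $z$ is the product of the augmentation in $(UF)^{\#}$ with a cycle of the second complex. The augmentation is the boundary of $\pm sx\otimes x^{\#}$, so $z$ bounds. This is a contradiction.

Thus for large $k$ the kernel of $Z_k\to{\rm Hom}(M_{\leq b},M_{\leq b+k})$ lies in $Z\cap E$, and the lemma follows. \hfill $\Box$

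\vspace{3mm}
Now let $e>(d+1)b$ and let $Y=Y_0\oplus\cdots\oplus Y_d$ be a subspace of $L_e$. Give $Y^{\#}$ degree $-e$, and let $R$ be the quotient of $\land Y^{\#}$ by a graded ideal. The identity of $Y_s$ is an element of $Y_s^{\#}\otimes Y_s$, and so defines an element
$$y_s\in R\otimes L$$
of degree zero. A {\sl word of length $j$} is a product $y_{s_1}\cdots y_{s_j}$. Words act on $R\otimes L$ and on $R\otimes M$.

The next lemma is a quantitative form of the bound on ad-nilpotent elements in Theorem 2 of \cite{Poly}.

\vspace{3mm}\noindent {\bf Lemma 2.} {\sl Suppose that every word of length $j$ annihilates $W$ and $M_{\leq b}$, and that every bracket of length $j$ in $y_0,\ldots,y_d$ vanishes. Put $J=(d+1)^2j$. Then $f_0f_1\cdots f_d=0$ in $R$ for all $f_s\in\land^JY_s^{\#}$.}

\vspace{3mm}\noindent {\bf proof:} We show that $f_d\cdots f_0\otimes z$ is a boundary in $R\otimes C$. This suffices, because $H(R\otimes C)=R\otimes H(C)$.

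Write $L_e=Y\oplus Y'$. For $0\leq s\leq d+1$ put
$$Q_s=L/(Y_s\oplus\cdots\oplus Y_d\oplus Y'\oplus L_{>e})\,,\qquad \Phi_s=(UQ_s)^{\#}\,.$$
The $\Phi_s$ form an increasing chain of submodules of $(UL)^{\#}$, and $\Phi_0$ contains $((UL)_{\leq b})^{\#}$. The subspace $Y_0\oplus\cdots\oplus Y_s$ is central in $Q_{s+1}$. The Poincar\'e--Birkhoff--Witt theorem therefore gives
$$\Phi_{s+1}\cong(\land Y_s)^{\#}\otimes\Phi_s\,,\eqno{(1)}$$
where $Y_s$ acts on the first factor, $Y_0,\ldots,Y_{s-1}$ act on the second, and $1\otimes\Phi_s$ is the submodule $\Phi_s$.

Let $P_s\subset R\otimes C$ be the $R$-span of the chains
$$sx_1\land\cdots\land sx_p\otimes u\cdot v\otimes\phi\,,\qquad v\in M_{\leq b}\,,\quad\phi\in\Phi_s\,,$$
of the following kind. Each $x_i$ is an iterated bracket of letters, and $u$ is a product of letters. A letter is a homogeneous element of $W$ or one of $y_0,\ldots,y_{s-1}$. In all, at most $d$ letters from $W$ occur. Each $P_s$ is a subcomplex, and $z\in P_0$.

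By the Jacobi identity, a bracket with $r\geq 1$ letters from $W$ is a combination of brackets of $r$ elements, each obtained by applying a word to an element of $W$. There is a similar expansion of $u\cdot v$, with one more word applied to $v$. The hypotheses therefore give
$$\mbox{a factor $x_i$ or $u\cdot v$ with at least $(d+1)j$ letters $y_t$ is zero.}\eqno{(2)}$$

Call $x_i$ {\sl low} if it has no letter $y_t$, and {\sl high} otherwise. Low factors lie in $L_{<e}$ and high factors in $R\otimes L_{\geq e}$. So the number of low factors defines a grading of $P_s$. Write $\partial=\partial_0+\partial_1$, where $\partial_0$ preserves this number and $\partial_1$ lowers it. Then $\partial_0$ is the Chevalley--Eilenberg differential of $L_{\geq e}$, with the low factors left untouched.

We construct cycles $z_s\in P_s$ such that $z_s$ is homologous to $f_{s-1}\cdots f_0\otimes z$ and each of its terms has at most $d-s$ low factors. Begin with $z_0=z$. Given $z_s$, with $s\leq d$, let $\zeta$ be its component with exactly $d-s$ low factors. Then $\partial_0\zeta=0$.

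For $\eta\in(\land^JY_s)^{\#}$, let $\zeta_\eta\in P_{s+1}$ be obtained from $\zeta$ by replacing each $\phi$ by $\eta\otimes\phi$, using (1). The high factors of $\zeta$ act on $\Phi_{s+1}$ through $R\otimes(Y_0\oplus\cdots\oplus Y_{s-1})$. Hence $\partial_0\zeta_\eta=0$.

Let $\rho$ be the action of $y_s$ on $\Phi_{s+1}$. Let $\theta$ be its action, as a derivation, on the high factors and on $M$. Let $\sigma$ be multiplication by $sy_s$. Cartan's formula for $L_{\geq e}$ reads
$$\rho+\theta=\pm(\partial_0\sigma+\sigma\partial_0)\,.$$
Since $L_{\geq e}$ acts on $\Phi_{s+1}$ through an abelian quotient, $\rho$ commutes with $\partial_0$. Hence so does $\theta$. Clearly $\rho$ and $\theta$ commute.

The operator $\theta^J$ distributes $J$ letters among at most $d+1$ factors of each term of $\zeta_\eta$, so $\theta^J\zeta_\eta=0$ by (2). On the other hand
$$\rho^J\zeta_\eta=\pm\langle\eta,y_s^J\rangle\,\zeta\,,$$
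where $y_s^J$ is computed in $\land^JY_s^{\#}\otimes\land^JY_s$. In characteristic zero the map $\eta\mapsto\langle\eta,y_s^J\rangle$ is an isomorphism onto $\land^JY_s^{\#}$. So we may choose $\eta$ with $\rho^J\zeta_\eta=f_s\zeta$. Then
$$f_s\zeta=(\rho^J-(-\theta)^J)\zeta_\eta=\partial_0h\,,\qquad h=\pm\,\sigma\sum_{i=0}^{J-1}\rho^i(-\theta)^{J-1-i}\zeta_\eta\,.$$
The chain $h$ lies in $P_{s+1}$ and has $d-s$ low factors. Thus $z_{s+1}=f_sz_s-\partial h$ has the required properties. At the last step $z_{d+1}=0$. \hfill $\Box$

\vspace{3mm}
We next turn Lemma 2 into an inequality. A similar count of products against relations appears, for Sullivan models, in \cite{IHES}. The {\sl coefficients} of an element of $\land^jY^{\#}\otimes V$ are its contractions with the linear forms on $V$. They span a subspace of $\land^jY^{\#}$ of dimension at most $\dim V$.

\vspace{3mm}\noindent {\bf Lemma 3.} {\sl There is a constant $B_0$ with the following property. Let $j\geq 1$, $e\geq B_0$ and $q=\ell_e\geq(ej)^{B_0}$. Choose each $Y_s$ of dimension $\lfloor q/(d+1)\rfloor$. Let $G_i\subset\land^{j_i}Y^{\#}$, $j_i\leq j$, be finitely many subspaces, and let $R$ be the quotient of $\land Y^{\#}$ by the ideal they generate. If every word of length $j$ annihilates $W$ in $R\otimes L$, then
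$$\sum_i\frac{\dim G_i}{q^{j_i}}\geq\frac12\,(2r)^{-r}\,,\qquad\mbox{where } r=(d+1)^3j\,.$$}

\noindent {\bf proof:} Fix a linear projection of graded spaces $L\to Z$. Let $G'\subset\land^jY^{\#}$ be spanned by the coefficients of the following elements: the words of length $j$ applied to $M_{\leq b}$, and the projections to $Z$ of the brackets of length $j$ in the $y_s$. By Lemma 1 and the hypothesis on $M$, there is a constant $B_1$ with
$$\dim G'\leq(d+1)^j(ej)^{B_1}\,.$$

Let $R'=R/(G')$. In $R'\otimes L$ a bracket of length $j$ in the $y_s$ commutes with $W$, so it lies in $R'\otimes Z$. It then equals its projection, which is zero. Thus Lemma 2 applies to $R'$. The ideal generated by $G'$ and the $G_i$ therefore contains the subspace $\land^JY_0^{\#}\cdots\land^JY_d^{\#}$ of $\land^rY^{\#}$. Comparing dimensions gives
$$\sum_i q^{r-j_i}\dim G_i+q^{r-j}\dim G'\geq\binom{\lfloor q/(d+1)\rfloor}{J}^{d+1}\geq\Big(\frac{q}{2r}\Big)^r\,.$$
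If $B_0$ is large enough, then $q^{-j}\dim G'\leq\frac12(2r)^{-r}$. \hfill $\Box$

\vspace{3mm}\noindent {\bf Proposition 1.} {\sl There is a constant $B$ with the following property. If $e\geq B$, $j\geq 2$ and $\ell_e\geq(ej)^B$, then for some $c$ with $1\leq c\leq b$,
$$\ell_{c+ie}\geq j^{-Bj}\,\ell_e^{\,i}\,,\qquad 0\leq i\leq j\,.$$}

\noindent {\bf proof:} Put $q=\ell_e$ and $V(c,i)=({\rm ad}\,L_e)^i(L_c)\subset L_{c+ie}$. Let $G$ be spanned by the coefficients of the words of length $j$ applied to $W$. Then
$$\dim G\leq(d+1)^j\,\dim W\,\sum_{c=1}^b\dim V(c,j)\,.$$
Apply Lemma 3 to the single subspace $G$. For a suitable constant $B\geq B_0$ it gives some $c$ with $\dim V(c,j)\geq j^{-Bj}q^j$. Finally, $\dim V(c,j)\leq q^{j-i}\dim V(c,i)$. \hfill $\Box$

\section{Periods}

Let $D$ be the least common multiple of $1,\ldots,b$. For each divisor $h$ of $D$ put
$$\lambda(h)=\limsup\frac{\log\ell_k}{k}\,,$$
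where $k\to\infty$ through the integers for which $\gcd(k,D)$ divides $h$. If $h'\mid h$ then $\lambda(h')\leq\lambda(h)$.

Let $g_1,\ldots,g_s$ be the divisors $g$ of $D$ such that $\lambda(g)>0$ and $\lambda(g)>\lambda(h)$ for every proper divisor $h$ of $g$. Put $\alpha_i=\lambda(g_i)$. Then $k$ is admissible exactly when $\lambda(\gcd(k,D))>0$, and in that case $\alpha(k)=\lambda(\gcd(k,D))$. We prove Theorem 2 with these pairs. None of them can be discarded, so the $g_i$ will be the periods.

\vspace{3mm}\noindent {\bf Lemma 4.} {\sl Let $c$ and $e$ be integers. Among any $D$ consecutive integers there is one, $i$, with $\gcd(c+ie,D)=\gcd(c,e,D)$.}

\vspace{3mm}\noindent {\bf proof:} Put $h=\gcd(c,e,D)$. A prime $p$ dividing $D/h$ does not divide both $c/h$ and $e/h$. So some residue of $i$ modulo $p$ makes $(c+ie)/h$ prime to $p$. Now use the Chinese remainder theorem. \hfill $\Box$

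\vspace{3mm}\noindent {\bf Proposition 2.} {\sl For inadmissible $k$, $\ell_k$ is bounded by a polynomial in $k$. For admissible $k$, $\ell_k$ is bounded by a constant times $\exp(\alpha(k)k)$.}

\vspace{3mm}\noindent {\bf proof:} Take $B\geq 1$ as in Proposition 1, and put $j=D+1$ and $B_2=j^{Bj}$. Call $e$ {\sl rich} if $e\geq e_0$ and $\ell_e\geq e^{2B}$, where $e_0$ is a large constant. For rich $e$ put
$$\mu(e)=\frac{\log(\ell_e/B_2)}{e+b}>0\,.$$
Proposition 1 and Lemma 4 give $e'=c+ie$, with $2\leq i\leq D+1$, such that $\gcd(e',D)$ divides $\gcd(e,D)$ and $\ell_{e'}\geq\ell_e^{\,i}/B_2$. Since $e'\leq(D+2)e$, the integer $e'$ is again rich, provided $e_0$ is large enough. Moreover $\ell_{e'}/B_2\geq(\ell_e/B_2)^i$ and $e'+b\leq i(e+b)$, so $\mu(e')\geq\mu(e)$.

Iterating, we find that $\lambda(\gcd(e,D))\geq\mu(e)>0$. Thus a rich $e$ is admissible and satisfies $\ell_e\leq B_2\exp(\alpha(e)(e+b))$. On the integers that are not rich, $\ell_k$ is bounded by a polynomial. \hfill $\Box$

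\vspace{3mm}\noindent {\bf Proposition 3.} {\sl Let $\nu(N)$ be one more than the sum of $\ell_k$ over the inadmissible $k\leq N$. Then $\nu(N)=O(\log N)$. If $L$ has finite depth, then $\nu$ is bounded.}

\vspace{3mm}\noindent {\bf proof:} The inadmissible integers form a union of classes modulo $D$. Fix such a class $\xi$, put $A=\bigoplus_{k\in\xi}L_k$, and let $K$ be the sub Lie algebra generated by $A$.

Let $x\in L$ be homogeneous, and apply homogeneous elements of $A$ to it one after another. By Lemma 4, among any $D$ consecutive degrees reached there is one whose gcd with $D$ divides $\gcd(\xi,D)$. That degree is inadmissible. So $UK\cdot x$ is spanned by elements $a_1\cdots a_t\cdot x'$ with $t<D$ and $a_i\in A$, where either $x'=x$ or $x'$ has inadmissible degree. Hence
$$\dim(UK\cdot x)_{\leq N}\leq\nu(N)^D\,.\eqno{(3)}$$
The same bound holds for $K=UK\cdot A$.

By Proposition 2, $\nu$ is bounded by a polynomial. So $K$ has finite polydepth by (P1). By (P2), $K_{\rm even}$ is finite dimensional and $\dim K_{\leq N}=O(\log N)$. Summing over $\xi$ gives $\nu(N)=O(\log N)$.

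Now suppose $L$ has finite depth, so that $M=\bk$. For large $m$, $A'=A_{\geq m}$ is concentrated in odd degrees and is abelian. Suppose it is infinite dimensional, and let $a_1,a_2,\ldots$ be a homogeneous basis in order of degree. Koszul's spectral sequence for $A'\subset L$ (see the proof of Proposition 1(ii) in \cite{Poly}) gives
$${\rm Tor}^{UA'}_i(\land^ps(L/A'),(UL)^{\#})\neq 0\,,\qquad\mbox{some } p+i=d\,.$$
The module $(UL)^{\#}$ is free over each exterior algebra $\land(a_1,\ldots,a_t)$, and so it is flat over $UA'$. Hence $i=0$. Dually, there is a non-zero $UA'$-linear map $\land^ds(L/A')\to UL$. Choose $\omega$ with non-zero image. Since $UL$ is $UA'$-free, there is $t_0$ such that $\land(a_i:i>t_0)$ acts freely on $\omega$.

Let $t=\dim A'_{\leq N}=O(\log N)$. The element $\omega$ is a finite sum of products of $d$ homogeneous elements. For large $N$, the orbits of these elements under $\land(a_1,\ldots,a_t)$ lie in degrees at most $N^2$. By (3),
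$$2^{t-t_0}\leq\dim\big(\land(a_1,\ldots,a_t)\cdot\omega\big)\leq B_3\,\nu(N^2)^{Dd}\,.$$
Taking logarithms and summing over $\xi$ gives $\nu(N)\leq B_4\log\nu(N^2)+B_4$ for large $N$. If $\nu$ were unbounded, this would force $\nu(N^2)\geq 4\nu(N)$ for all large $N$. Then $\nu(N^{2^i})\geq 4^i$ for all $i$, contrary to $\nu(N)=O(\log N)$. \hfill $\Box$

\vspace{3mm}\noindent {\bf Example 1.} The logarithm in Proposition 3 cannot be omitted. Let $L$ be abelian, with one basis element in each degree $2^i+1$, $i\geq 1$. Then $UL$ has polynomial growth, so $L$ has finite polydepth (compare Example 3 of \cite{Poly}). No degree is admissible.

\section{Proof of Theorems 2 and 3}

Parts (i) and (ii) of Theorem 2 are Propositions 3 and 2. For part (iii), fix $g=g_i$ and numbers $0<\beta<\beta_0<\lambda(g)$. Increasing $\beta$ if necessary, we may assume that $\beta>\lambda(h)$ for all proper divisors $h$ of $g$. Then
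$$\ell_k<\exp(\beta k)\quad\mbox{if $k$ is large and $\gcd(k,D)$ is a proper divisor of $g$.}\eqno{(4)}$$
Call an integer $m$ {\sl $\gamma$-good} if $\ell_{gm}\geq\exp(\gamma gm)$. We must show that almost all $m$ are $\beta$-good.

\vspace{3mm}\noindent {\bf Lemma 5.} {\sl The following holds for all sufficiently large $m$ with $\gcd(gm,D)=g$. Suppose $m$ is $\gamma$-good, where $\beta+m^{-1/3}\leq\gamma\leq\beta_0$, and let $m^2\leq N\leq\exp\sqrt m$. Then there is an integer $a$, prime to $m$, such that every integer in $[N,2N)$ congruent to $a$ modulo $m$ is $(\gamma-m^{-1/3})$-good.}

\vspace{3mm}\noindent {\bf proof:} Put $e=gm$ and $j=\lceil 2N/m\rceil$. Then $2\leq j\leq 3N/m$, and $(ej)^B\leq(3gN)^B\leq\ell_e$ because $m$ is large. Let $c$ be given by Proposition 1. If $k\equiv c \pmod e$ and $gN\leq k<2gN$, then $k=c+ie$ with $0\leq i\leq j$. So
$$\log\ell_k\geq\gamma(k-c)-Bj\log j\geq\gamma k-\beta_0b-\frac{3BN}{\sqrt m}\geq(\gamma-m^{-1/3})k\,.$$
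These $k$ include at least $D$ consecutive terms of the progression. By Lemma 4, one of them has $\gcd(k,D)=\gcd(c,g)$. By (4) this is not a proper divisor of $g$, and so $c=ga$ for some integer $a$. Since $c$ divides $D$, $\gcd(c,e)$ divides $\gcd(D,e)=g$. Hence $a$ is prime to $m$. \hfill $\Box$

\vspace{3mm}
By (4) and the definition of $\lambda(g)$, there are arbitrarily large $\beta_0$-good integers $m_0$ with $\gcd(gm_0,D)=g$. Choose one, and put
$$T_0=m_0\,,\quad T_{t+1}=\exp(T_t^{1/4})\,,\qquad\gamma_0=\beta_0\,,\quad\gamma_{t+1}=\gamma_t-T_t^{-1/3}\,.$$
We take $m_0$ so large that every $\gamma_t$ exceeds $\beta$ and the estimates below hold. For $t\geq 1$, let ${\cal P}_t$ be the set of $\gamma_t$-good primes $p$ with
$$T_t\leq p\leq\exp(T_{t-1}^{1/3})\,.$$
These primes exceed $D$, so $\gcd(gp,D)=g$.

We shall use the Siegel--Walfisz theorem (\cite{Dav}, Chapter 22) in the following form. If $N$ is large and $u\leq(\log N)^{16}$, then the number of primes in $[N,2N)$ in any reduced class modulo $u$ lies between $0.9$ and $1.1$ times $N/(\varphi(u)\log N)$. Here $\varphi$ is Euler's function.

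\vspace{3mm}\noindent {\bf Lemma 6.} {\sl $\sum_{p\in{\cal P}_t}1/p\to\infty$ as $t\to\infty$.}

\vspace{3mm}\noindent {\bf proof:} Put ${\cal Q}_0=\{m_0\}$, and ${\cal Q}_t={\cal P}_t\cap[T_t,T_t^2]$ for $t\geq 1$. We show by induction that
$$\sum_{m\in{\cal Q}_t}\frac1{\varphi(m)}\geq\sigma_t\,,\qquad\mbox{where }\sigma_t=\frac{1}{4^tm_0}\,.\eqno{(5)}$$
This is clear for $t=0$. Assume it for $t$, and choose a minimal subset ${\cal Q}\subset{\cal Q}_t$ for which $\sigma=\sum_{m\in{\cal Q}}1/\varphi(m)\geq\sigma_t$. Then $\sigma\leq 1/4$, and the members of ${\cal Q}$ are pairwise coprime.

Let $T_t^{1/4}\leq\log N\leq T_t^{1/3}$. Each $m\in{\cal Q}$ satisfies $m^2\leq(\log N)^{16}\leq N\leq\exp\sqrt m$. So Lemma 5 gives a reduced class modulo $m$ whose members in $[N,2N)$ are $\gamma_{t+1}$-good. Count the primes in these classes and subtract those in the pairwise intersections. The number of $\gamma_{t+1}$-good primes in $[N,2N)$ is then at least
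$$(0.9\,\sigma-0.55\,\sigma^2)\frac{N}{\log N}\geq\frac{3\sigma_t}{4}\cdot\frac{N}{\log N}\,.$$
Their reciprocals have sum at least $3\sigma_t/(8\log N)$.

Now let $T_{t+1}^2\leq x\leq\exp(T_t^{1/3})$, and sum over the $N=2^iT_{t+1}$ with $2N\leq x$. Since $3/(8\log 2)>1/2$, we obtain
$$\sum_{p\in{\cal P}_{t+1},\;p\leq x}\frac1p\geq\frac{\sigma_t}{2}\,\log\frac{\log x}{\log T_{t+1}}\,.$$
The choice $x=T_{t+1}^2$ gives (5) for $t+1$. The choice $x=\exp(T_t^{1/3})$ gives
$$\sum_{p\in{\cal P}_{t+1}}\frac1p\geq\frac{\sigma_t\log T_t}{24}\,.$$
The right side tends to infinity, because $T_t$ grows like a tower of exponentials. \hfill $\Box$

\vspace{3mm}\noindent {\bf proof of Theorem 2(iii):} Consecutive intervals $[\,3T_{t-1}^{1/3},\,T_t^{1/2}\,]$, $t\geq 1$, overlap. So for large $N$ one of them contains $\log N$, and its index $t$ tends to infinity with $N$. Each $p\in{\cal P}_t$ then satisfies $p^3\leq N\leq\exp\sqrt p$. By Lemma 5 there is a class $a_p$ modulo $p$ whose members in $[N,2N)$ are $\beta$-good.

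We finish with Tur\'an's second moment argument. Put $S=\sum_{p\in{\cal P}_t}1/p$, and let $\omega(m)$ be the number of $p\in{\cal P}_t$ with $m\equiv a_p\pmod p$. Expand the square below. Each pair of distinct primes contributes $O(1)$, by the Chinese remainder theorem, and $|{\cal P}_t|\leq N^{1/3}$. Hence
$$\sum_{N\leq m<2N}(\omega(m)-S)^2\leq NS+O(N^{2/3})\,.$$
An integer $m\in[N,2N)$ that is not $\beta$-good has $\omega(m)=0$. By Lemma 6, the number of such $m$ is at most $N/S+O(N^{2/3})=o(N)$. \hfill $\Box$

\vspace{3mm}\noindent {\bf proof of Theorem 3:} We may assume $L$ is infinite dimensional. We first find $u\geq 1$ such that $(UL)_u$ annihilates no non-zero element of $L$ of large degree. If $L_e$ has finite dimensional centralizer, take $u=e$.

In the other case, which is close to Case B in Proposition 5 of \cite{Poly}, let $A$ be a maximal abelian graded sub Lie algebra of $L_{\rm even}$. It has a finite homogeneous basis $x_1,\ldots,x_r$. The centralizer of $A$ in $L$ has even part $A$. Its part in large degrees is therefore abelian, and so the centralizer is finite dimensional. Let $u$ be a common multiple of the degrees of the $x_i$. If $(UL)_u$ annihilates a homogeneous $x\neq 0$, then so does a power of each $x_i$. Hence $UA\cdot x$ is finite dimensional, and its elements of top degree centralize $A$. This bounds $\deg x$.

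In either case $\ell_{k+u}\geq\ell_k/\dim(UL)_u$ for large $k$. Let $0<\beta<\beta'<\alpha_i$ and $0<\varepsilon<1$. If $k$ is a large multiple of $g_i$, Theorem 2(iii) gives $k'\in[(1-\varepsilon)k,k]$ with $k'\equiv k\pmod{g_iu}$ and $\ell_{k'}\geq\exp(\beta'k')$. Thus
$$\log\ell_k\geq(1-\varepsilon)\beta'k-\varepsilon k\log\dim(UL)_u\,,$$
which is at least $\beta k$ when $\varepsilon$ is small.

Finally, sub Lie algebras inherit finite global dimension, and an infinite dimensional abelian Lie algebra has infinite global dimension. \hfill $\Box$

\section{Homotopy groups}

\noindent {\bf proof of Theorem 4:} Write $L=L_X=H(\LL(V),\partial)$, where $(\LL(V),\partial)$ is the minimal Quillen model of $X$ \cite{Book}. Thus $V_i\cong H_{i+1}(X;{\mathbb Q})$ for $i\geq 1$. We keep the notation of Sections 1 and 2, with $M={\mathbb Q}$.

Let $g$ be a period. Choose $\beta$ with $0<\beta<\lambda(g)$ and $\beta>\lambda(h)$ for all proper divisors $h$ of $g$. There is a class $\xi$ modulo $D$, with $\gcd(\xi,D)=g$, that contains infinitely many $e$ with $\ell_e\geq\exp(\beta e)$. By Lemma 4 choose positive integers $j_1,\ldots,j_b$ such that
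$$j_i\geq i\,j_{i-1}\quad(i\geq 2)\,,\qquad\gcd(i+j_i\xi,D)=\gcd(i,g)\,.$$
Put $j=b\,j_b$.

\vspace{2mm}\noindent {\bf Step 1.} We construct free differential Lie algebras in whose homology long words annihilate $W$.

Let $F$ be the free Lie algebra on cycles $t_0,\ldots,t_d$ of degree zero. Let $T=UF$, and let $T^p$ be spanned by the products of $p$ of the $t_s$. Everything below carries a second grading, {\sl weight}, which counts the $t_s$. Put
$${\cal N}_0=\LL(V_{\leq b})\amalg F=\LL(T\otimes V_{\leq b})\rtimes F\,,$$
where $u\otimes v$ stands for $u\cdot v$. For $1\leq i\leq b$ let ${\cal N}_i$ be the quotient of ${\cal N}_{i-1}$ by the ideal generated by $T^{j_i}\cdot V_i$. This has the effect of deleting the free generators $T^{\geq j_i}\otimes V_i$.

Each element of $\partial V_i$ is a combination of brackets of at most $i-1$ elements of $V_{<i}$. Since $j_i\geq i\,j_{i-1}$, the elements of $T^{j_i}\cdot V_i$ are cycles in ${\cal N}_{i-1}$. So ${\cal N}_i$ inherits a differential. Put $S_i=s(T^{j_i}\otimes V_i)$, with $\partial s(u\otimes v)=u\cdot v$. Then
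$${\cal N}_{i-1}\amalg\LL(S_i)\longrightarrow{\cal N}_i\eqno{(6)}$$
is a quasi-isomorphism. Indeed, both sides are semidirect products of $F$ with a free Lie algebra on generators of positive degree. On generators, the kernel of (6) is $(T\otimes S_i)\oplus(T^{\geq j_i}\otimes V_i)$, and $\partial$ maps the first summand isomorphically onto the second.

Put ${\cal M}_0={\cal N}_0$. Given a surjective quasi-isomorphism ${\cal M}_{i-1}\to{\cal N}_{i-1}$, lift the cycles $\partial S_i$ to cycles of the same degree and weight in ${\cal M}_{i-1}$. Use these lifts to define the differential in ${\cal M}_i={\cal M}_{i-1}\amalg\LL(S_i)$. Filtering by the number of factors from $S_i$ shows that ${\cal M}_i\to{\cal N}_{i-1}\amalg\LL(S_i)$ is a quasi-isomorphism. By (6), ${\cal M}_i\to{\cal N}_i$ is a surjective quasi-isomorphism.

An element of $W$ is represented by a cycle $w\in\LL(V_{\leq b})$, which is a combination of brackets of length at most $b$. So $T^j\cdot w=0$ in ${\cal N}_b$. Hence $T^j\cdot w$ consists of boundaries in ${\cal M}_b$.

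\vspace{2mm}\noindent {\bf Step 2.} Take a large $e\in\xi$ with $\ell_e\geq\exp(\beta e)$, and choose $Y$ as in Lemma 3. Put $R_0=\land Y^{\#}$, and give $\land^pY^{\#}$ weight $p$. Define a weight-preserving morphism
$$\psi_0:{\cal M}_0\to R_0\otimes\LL(V)$$
as the inclusion on $V_{\leq b}$, sending $t_s$ to a cycle that represents $y_s$.

Suppose $\psi_{i-1}:{\cal M}_{i-1}\to R_{i-1}\otimes\LL(V)$ has been constructed. The cycles $\psi_{i-1}(\partial S_i)$ have degree $i$ and weight $j_i$, so their classes lie in $R_{i-1}\otimes L_{i+j_ie}$. Lift the span of their coefficients to a subspace $G_i\subset\land^{j_i}Y^{\#}$. Then
$$\dim G_i\leq(d+1)^{j_i}\,\dim V_i\cdot\ell_{i+j_ie}\,.$$
Over $R_i=R_{i-1}/(G_i)$ these cycles are boundaries. So $\psi_{i-1}$ extends to a weight-preserving morphism $\psi_i:{\cal M}_i\to R_i\otimes\LL(V)$.

By Step 1, every word of length $j$ annihilates $W$ in $R_b\otimes L$. Lemma 3 now gives $i\leq b$ with $V_i\neq 0$ and
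$$\ell_{i+j_ie}\geq\varepsilon\,\ell_e^{\,j_i}\,,$$
where $\varepsilon>0$ does not depend on $e$. The same $i$ occurs for infinitely many $e$. Since $\gcd(i+j_ie,D)=\gcd(i,g)$, it follows that $\lambda(\gcd(i,g))\geq\beta$. By the choice of $\beta$, $g$ divides $i$. Take $m=i+1$. \hfill $\Box$

\vspace{3mm}\noindent {\bf proof of Theorem 1:} A finite complex has finite category, so $L_X$ has finite depth. Apply Theorem 2. The periods are less than $n$ by Theorem 4. The $\alpha_i$ are finite, because $L_X$ is the homology of a finitely generated free Lie algebra. This gives (i) and (ii).

For each $t\geq 1$, the admissible $k$ with $\rk\pi_{k+1}(X)<\exp((\alpha(k)-1/t)k)$ form a set $E_t$ of density zero. A diagonal argument gives one set of density zero that contains all but finitely many members of each $E_t$. Together with (ii), this proves (iii). \hfill $\Box$

\vspace{3mm}\noindent {\bf proof of the Corollary:} Suppose a progression contains infinitely many degrees $k$ with $\pi_k(X)$ infinite. By Theorem 1(i) it meets some $1+g_i{\mathbb N}$. The intersection is a progression, and Theorem 1(iii) applies to almost all of its members. This proves (i). In case (ii), some $g_i<n$ divides an integer with no prime factor less than $n$. So $g_i=1$, and every $k$ is admissible. \hfill $\Box$

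\vspace{3mm}\noindent {\bf Example 2.} Let $g_1,\ldots,g_s\geq 1$ and $r_1,\ldots,r_s\geq 2$ be integers. Let $X_i$ be a wedge of $r_i$ spheres of dimension $g_i+1$, and put $X=X_1\times\cdots\times X_s$. The Lie algebra $L_{X_i}$ is free on $r_i$ generators of degree $g_i$, and its dimension in degree $pg_i$ is asymptotic to $r_i^p/p$. So Theorem 1 holds for $X$ with the given $g_i$ and with $\alpha_i=(\log r_i)/g_i$. Thus every finite union of sets $g{\mathbb N}$ arises, and different residue classes can grow at different exponential rates. The complex $S^n\vee S^n$ has period $n-1$, so the bound on the $g_i$ in Theorem 1 is sharp.

\end{document}
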